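\documentclass[12pt]{amsart}
\usepackage{amsmath,amsfonts,amsthm,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\n}{\nabla}
\newcommand{\me}{\mathcal{E}}
\newcommand{\ml}{\mathcal{L}}
\newcommand{\Ro}{\mathring{R}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fp}{\mathfrak{p}}

\begin{document}
\title[Spectral Isolation and Stability]{Spectral isolation and stability of locally symmetric spaces of noncompact type}
\author{Claude}
\date{Autonomous unpublished manuscript}

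\begin{abstract}
We study the Laplace spectrum near a closed locally symmetric space of noncompact type by treating the heat invariants as curvature functionals. We show that every such space is spectrally isolated: a nearby Riemannian metric with the same spectrum is isometric to it. There is no restriction on the rank, the lattice, or the scaling of the factors. Consequently, these spaces have no non-trivial isospectral deformations. If the universal cover is irreducible and of dimension at least three, we also show that the metric is a strict local minimizer of a quadratic curvature functional built from the first three heat invariants. In this case these three numbers determine the metric, up to isometry, in a $C^{2,\alpha}$-neighborhood.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Heat invariants}
Let $(M,g)$ be a closed, connected Riemannian $n$-manifold. Two metrics are \emph{isospectral} if their Laplacians on functions have the same eigenvalues with the same multiplicities. The expansion
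\begin{align*}
\operatorname{Tr} e^{s\Delta}\sim(4\pi s)^{-n/2}\sum_{j\ge0}a_j[g]\,s^j,\qquad s\to0,
\end{align*}
defines Riemannian functionals $a_j$ which agree on isospectral metrics. The first three are
\begin{align}\label{heat}
a_0=Vol(g),\quad a_1=\frac16\int R\,dV,\quad
a_2=\frac1{360}\int\big(2|Rm|^2-2|Ric|^2+5R^2\big)\,dV.
\end{align}
In particular, $a_2$ is a quadratic curvature functional. Gursky and Viaclovsky \cite{GV15} proved local rigidity theorems for such functionals at Einstein metrics. They fix a gauge, estimate the second variation on transverse-traceless and conformal variations, and then pass from coercivity to a statement about all nearby metrics. In this article we apply their method to the inverse spectral problem.

Throughout, $(M,g)$ is \emph{locally symmetric of noncompact type}. That is, the universal cover $\tilde M$ is a symmetric space of nonpositive curvature with no Euclidean factor. Its irreducible factors may be scaled arbitrarily, so $g$ need not be Einstein.

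\subsection{Spectral isolation}
Such a space is in general not determined by its spectrum, by the examples of Vign\'eras \cite{Vig80} and Spatzier \cite{Spa89}. The natural question is therefore a local one.

\begin{definition}
A metric $g$ is \emph{spectrally isolated}, or \emph{locally audible}, if it has a $C^\infty$-neighborhood in the space of all Riemannian metrics on $M$ in which every metric isospectral to $g$ is isometric to $g$.
\end{definition}

Whether symmetric metrics can be distinguished from other metrics by their spectra is a long-standing question; see the introduction of \cite{GSS10}. Spectral isolation was proved for round spheres by Tanno \cite{Tan80}, for flat metrics by Kuwabara \cite{Kuw80}, and for real hyperbolic metrics by Sharafutdinov \cite{Sha09}. Recently, DeWitt, Durham, Marshall Reber and O'Hare \cite{DDMO26} treated negatively curved metrics with exponentially separated length spectrum, a class which includes the locally symmetric metrics of rank one. The absence of isospectral deformations in negative curvature is due to Guillemin--Kazhdan \cite{GK80} for surfaces and to Croke--Sharafutdinov \cite{CS98} in general.

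These results do not apply in higher rank, where the geodesic flow is not Anosov and closed geodesics come in families of varying dimension. To our knowledge, even the existence of isospectral deformations was undecided there. Our main theorem settles the problem in every rank.

\begin{theorem}\label{Main}
Every closed locally symmetric space of noncompact type is spectrally isolated.
\end{theorem}

\begin{corollary}\label{Deform}
Let $g_t$, $0\le t\le1$, be a path of isospectral metrics on a closed manifold, continuous in the $C^\infty$-topology. If $g_0$ is locally symmetric of noncompact type, then every $g_t$ is isometric to $g_0$.
\end{corollary}

\subsection{Stability and local minimization}
When $\tilde M$ is irreducible, much less than the whole spectrum is needed. Normalize $g$ so that $Ric(g)=-g$, and consider the functional
\begin{align}\label{Edef}
\me=\int\big(2|Rm|^2-2|Ric|^2+5R^2+(10n-12)R-c\big)\,dV.
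\end{align}
By irreducibility, its gradient at $g$ is a constant multiple of $g$. Hence there is a unique constant $c$ for which $g$ is critical, and we fix this value.

\begin{theorem}\label{Stable}
Let $(M,g)$ be a closed locally symmetric space of noncompact type with $\tilde M$ irreducible, $n\ge3$, and $Ric(g)=-g$. Then there are a $C^{2,\alpha}$-neighborhood $U$ of $g$ and a constant $C$ such that each $\tilde g\in U$ satisfies
\begin{align}\label{quant}
\|\phi^*\tilde g-g\|_{H^2}^2\le C\big(\me[\tilde g]-\me[g]\big)
\end{align}
for some $C^{3,\alpha}$-diffeomorphism $\phi$. In particular, if $\tilde g\in U$ and $a_j[\tilde g]=a_j[g]$ for $j=0,1,2$, then $\tilde g$ is isometric to $g$.
\end{theorem}

This strengthens the known results in rank one as well, since no information about closed geodesics is used. In contrast with the results of \cite{GV15} on $\int|Ric|^2\,dV$ at negative Einstein metrics in dimensions $n\ge5$, there is no assumption on $\lambda_1(-\Delta)$.

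\subsection{Infinitesimal rigidity}
For general $\tilde M$ we use a higher heat invariant. Its second variation is coercive only up to lower order terms, so it yields a non-zero limiting variation $h$ rather than an immediate contradiction. The wave trace shows that $h$ does not shorten any closed geodesic. The proof of Theorem \ref{Main} is then completed by the following.

\begin{theorem}\label{Xray}
Let $(M,g)$ be a closed locally symmetric space of noncompact type, and let $h$ be a smooth symmetric $2$-tensor. Assume that
\begin{align}\label{signs}
\int_M\tr h\,dV\le0,\qquad\int_\gamma h(\dot\gamma,\dot\gamma)\,dt\ge0\quad\text{for every closed geodesic }\gamma.
\end{align}
Then $h=\ml_Vg$ is the Lie derivative of $g$ along a vector field $V$.
\end{theorem}

Applying this to $h$ or $-h$, we see that a tensor which integrates to zero over every closed geodesic is a Lie derivative of $g$.

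\subsection{Examples}\mbox{}

\noindent$\bullet$ Both Theorem \ref{Main} and Theorem \ref{Stable} apply to closed quotients of $SL(m,\RR)/SO(m)$, $m\ge3$, and of irreducible bounded symmetric domains other than the disc.

\smallskip
\noindent$\bullet$ Theorem \ref{Main} also applies to all closed quotients of products of hyperbolic planes, whether or not the lattice is irreducible.

\smallskip
\noindent$\bullet$ The last assertion of Theorem \ref{Stable} does not extend to all reducible spaces. Scaling the factors of a product of four hyperbolic surfaces gives a four-parameter family of metrics. Through a generic member there is a curve of non-isometric metrics on which $a_0,a_1,a_2$ are constant.

\subsection{Related methods}
Besides \cite{GV15}, we borrow several ideas. Sharafutdinov \cite{Sha09} used heat invariants to extract a non-zero limiting variation in constant curvature. The use of the heat kernel, one free homotopy class at a time, goes back to Colin de Verdi\`ere \cite{CdV73}. In negative curvature, length inequalities are combined with volume in \cite{CD04,GL19}. Solving cohomological equations by decay of matrix coefficients follows Katok--Spatzier \cite{KSp94}. The last step of our proof of Theorem \ref{Xray} is the argument of \cite{GK80}, in the form given in \cite{PSU15}.

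\section{Local properties of isospectral sets}\label{LocalSec}

We write $(\delta h)_j=\n^ih_{ij}$. Unlabelled norms $\|\cdot\|$ and the pairing $(\cdot,\cdot)$ are those of $L^2$. Since $Ric(g)<0$, Bochner's formula shows that $g$ has no non-zero conformal Killing fields.

\subsection{Slicing}
We need the following form of Ebin's slice theorem \cite{Ebi70}; compare \cite[Section 2]{GV15}.

\begin{lemma}\label{Slice}
For each metric $\tilde g$ near $g$ in $C^{2,\alpha}$, there is a $C^{3,\alpha}$-diffeomorphism $\phi$, homotopic to the identity, such that $\theta=\phi^*\tilde g-g$ satisfies $\delta\theta=0$. For each $k\ge2$ we have $\|\theta\|_{C^{k,\alpha}}\le C_k\|\tilde g-g\|_{C^{k,\alpha}}$, provided the right-hand side is sufficiently small.
\end{lemma}

\begin{proof}
For a small vector field $V$ let $\psi_V(x)=\exp_xV(x)$. Since $g$ is smooth, $(V,\tilde g)\mapsto\delta_{\psi_V^*g}\,\tilde g$ is a smooth map $C^{k+1,\alpha}\times C^{k,\alpha}\to C^{k-1,\alpha}$ near $(0,g)$. Its derivative in $V$ at that point is $V\mapsto-\delta\ml_Vg$. This operator is elliptic and self-adjoint, and its kernel consists of Killing fields, so it is invertible. The implicit function theorem gives a small $V$ with $\delta_{\psi_V^*g}\,\tilde g=0$, which by local uniqueness does not depend on $k$. Take $\phi=\psi_V^{-1}$.
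\end{proof}

Suppose $\mathcal F$ is the integral of a smooth function of the $j$-jet of the metric, and $g$ is critical for $\mathcal F$. Taylor's formula, applied to the integrand, gives
\begin{align}\label{Taylor}
\mathcal F[g+\theta]-\mathcal F[g]=\tfrac12\mathcal F''(\theta,\theta)+O\big(\|\theta\|_{C^j}\|\theta\|_{H^j}^2\big).
\end{align}

\subsection{Compactness}
By a theorem of Gilkey \cite{Gil88}, for $j\ge3$ we have
\begin{align}\label{Gilkey}
(-1)^ja_j=\int\big(c_j|\n^{j-2}Ric|^2+c_j'|\n^{j-2}R|^2+P_j\big)\,dV,
\end{align}
where $c_j,c_j'>0$ and $P_j$ is a polynomial in $Rm,\n Rm,\dots,\n^{j-3}Rm$.

\begin{proposition}\label{Compact}
For each sufficiently large $j$ there are $\epsilon_j,C_j>0$ with the following property. If $\delta\theta=0$, $\|\theta\|_{C^j}<\epsilon_j$, and $a_l[g+\theta]=a_l[g]$ for $l\le j$, then $\|\theta\|_{H^j}\le C_j\|\theta\|$.
\end{proposition}

\begin{proof}
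The gradient of $a_j$ at $g$ is invariant under local isometries, hence parallel. The space of parallel symmetric $2$-tensors is finite dimensional, so there is $j_0\ge2$ such that the gradients of $a_0,\dots,a_{j_0}$ span those of all the $a_j$. For $j>j_0$ we can therefore choose constants $b_l$ so that $g$ is critical for
\begin{align*}
\mathcal F=(-1)^ja_j-\sum_{l\le j_0}b_la_l.
\end{align*}
The tensors $\n^{j-2}Ric$ and $\n^{j-2}R$ vanish at $g$, and the other terms of $\mathcal F$ involve at most $j-1$ derivatives of the metric. Thus
\begin{align*}
\tfrac12\mathcal F''(\theta,\theta)\ge c_j\|(\n^{j-2}Ric)'\theta\|^2-C\|\theta\|^2_{H^{j-1}}.
\end{align*}
Since $\delta\theta=0$, we have $(\n^{j-2}Ric)'\theta=-\frac12\n^{j-2}(\Delta\theta+\n^2\tr\theta)$ up to terms of order less than $j$. The operator $\theta\mapsto\Delta\theta+\n^2\tr\theta$ is elliptic: if $|\xi|^2\theta+(\tr\theta)\,\xi\otimes\xi=0$ with $\xi\ne0$, then taking the trace gives $\tr\theta=0$, and so $\theta=0$. By the elliptic estimate and interpolation,
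\begin{align*}
\mathcal F''(\theta,\theta)\ge C^{-1}\|\theta\|^2_{H^j}-C\|\theta\|^2.
\end{align*}
The left-hand side of \eqref{Taylor} vanishes, and the remainder can be absorbed if $\epsilon_j$ is small.
\end{proof}

\section{Second variation at a locally symmetric metric}\label{SV}

In this section we prove Theorem \ref{Stable}, so $\tilde M$ is irreducible, $n\ge3$, and $Ric=-g$. We work in orthonormal frames, with $Ric_{jl}=R_{ijil}$, and set
\begin{align*}
(\Ro h)_{ij}=R_{ikjl}h_{kl},\qquad \check R_{ij}=R_{iabc}R_{jabc},\qquad \Delta_E=-\Delta-2\Ro.
\end{align*}
At $g$, irreducibility gives $\check R=\frac1n|Rm|^2g$.

\begin{lemma}\label{Curv}
The curvature operator of $g$ is nonpositive, $|Rm|^2\le2n$, and the eigenvalues of $\Ro$ lie in $[-1,1]$.
\end{lemma}

\begin{proof}
Let $\fg=\fk\oplus\fp$ be the Cartan decomposition and $\kappa$ the Killing form. Our normalization means that $g=\frac12\kappa$ on $\fp$. Give $\fk$ the inner product $-\frac12\kappa$. The curvature operator is then $-\beta^*\beta$, where $\beta:\Lambda^2\fp\to\fk$ is the bracket. For $A\in\fk$,
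\begin{align*}
|\beta^*A|^2=-\tfrac12\tr\big((\operatorname{ad}A)^2|_{\fp}\big)\le-\tfrac12\kappa(A,A)=|A|^2.
\end{align*}
So the eigenvalues of $\beta^*\beta$ lie in $[0,1]$. Their sum is $n/2$, whence $|Rm|^2=4\tr\big((\beta^*\beta)^2\big)\le2n$.

If $h$ is diagonal with entries $x_i$, then $\langle\Ro h,h\rangle=\sum K_{ij}x_ix_j$. The sectional curvatures satisfy $\sum_j|K_{ij}|=1$, and the last claim follows.
\end{proof}

\subsection{The Jacobi form}
Let $GB=|Rm|^2-4|Ric|^2+R^2$. We can rewrite \eqref{Edef} as
\begin{align}\label{Esplit}
\me=\int\big(6|Ric+g|^2+3(R+n)^2\big)\,dV+2\int\big(GB+2(n-6)R-c'\big)\,dV,
\end{align}
where $c'$ is a constant and every term is computed in the variable metric. The first integral vanishes to second order at $g$, so $g$ is critical for the second integral as well. By the Lanczos--Lovelock formula \cite{Lov71}, the gradient of $\int(GB+2(n-6)R-c')\,dV$ is
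\begin{align}\label{Grad}
\begin{split}
\mathcal G={}&-2\big(R\,Ric-2Ric^2-2\Ro(Ric)+\check R\big)-2(n-6)Ric\\
&+\tfrac12\big(GB+2(n-6)R-c'\big)g.
\end{split}
\end{align}

Given a variation $h$, we let a prime denote the derivative of components in an orthonormal frame moving by $e_i'=-\frac12h(e_i)$. Put
\begin{align*}
A_{klj}=\n_kh_{lj}-\n_lh_{kj},\qquad Z_{ijkl}=\tfrac12\big(h_{ip}R_{pjkl}+h_{jp}R_{ipkl}\big).
\end{align*}
The structure equations give the variation $S=Rm'$ as
\begin{align}\label{Sform}
S_{ijkl}=-\tfrac12\big(\n_iA_{klj}-\n_jA_{kli}\big)-Z_{ijkl}.
\end{align}
Write $r=Ric'$ and $\rho=R'=\tr r$. By \eqref{Esplit},
\begin{align}\label{Qdef}
Q(h):=\tfrac12\me''(h,h)=6\|r\|^2+3\|\rho\|^2+B(h,h),
\end{align}
where $B(h,k)=(\mathcal G'h,k)$. The form $B$ is symmetric, since it is a Hessian at a critical point.

The trace of \eqref{Grad} is $\frac{n-4}2GB+(n-6)(n-2)R$ plus a constant, and $GB'=2\langle Rm,S\rangle-2(n-4)\rho$. Using \eqref{Sform} and $\n Rm=0$, we obtain for any function $f$
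\begin{align}\label{Btrace}
\begin{split}
B(h,fg)&=\int f\big((n-4)\langle Rm,S\rangle-4\rho\big)\,dV\\
&=(n-4)\int\Big(R_{ijkl}\n_if\,A_{klj}-\frac{|Rm|^2}nf\tr h\Big)dV-4(\rho,f).
\end{split}
\end{align}

\subsection{Transverse-traceless variations}
Let $h=z$ satisfy $\delta z=0$ and $\tr z=0$. Then $\rho=0$, and $r=\frac12\Delta_Ez$ is again transverse-traceless \cite[Chapter 12]{Bes87}. Define
\begin{align*}
\mathcal N(z)=-\int R_{ipkl}A_{ipj}A_{klj}\,dV,
\end{align*}
which is nonnegative by Lemma \ref{Curv}.

\begin{proposition}\label{TT}
We have $Q(z)\ge\frac14\|\Delta_Ez\|^2+\mathcal N(z)$.
\end{proposition}

\begin{proof}
The terms of \eqref{Grad} vary as follows:
\begin{align*}
(R\,Ric)'=-nr,\quad(Ric^2)'=-2r,\quad\big(\Ro(Ric)\big)'=\Ro r-r,\quad\langle\check R',z\rangle=2\langle S,Z\rangle.
\end{align*}
The multiples of $(r,z)$ cancel, and we get $B(z,z)=4(r,\Ro z)-4(S,Z)$. Since $\delta z=0$, we have $\n_iZ_{ijkl}=\frac14R_{ipkl}A_{ipj}$. Integrating by parts in \eqref{Sform} gives $(S,Z)=-\frac14\mathcal N(z)-\|Z\|^2$. Therefore
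\begin{align}\label{QTT}
Q(z)=\tfrac32\|\Delta_Ez\|^2+2(\Delta_Ez,\Ro z)+\mathcal N(z)+4\|Z\|^2.
\end{align}

For an arbitrary symmetric tensor $h$, commuting derivatives gives Koiso's identity \cite{Koi78}
\begin{align*}
(\Delta_Eh,h)=\tfrac12\|A\|^2+\|\delta h\|^2+(h-\Ro h,h).
\end{align*}
As $\Ro$ is parallel, it commutes with $\Delta_E$. On a joint eigenspace where $\Delta_E=x$ and $\Ro=y$, we thus have $|y|\le1$ and $x\ge1-y\ge0$. Hence
\begin{align*}
\tfrac32x^2+2xy\ge\tfrac14x^2+x\big(\tfrac54(1-y)+2y\big)\ge\tfrac14x^2,
\end{align*}
and the result follows from \eqref{QTT}.
\end{proof}

\subsection{Conformal variations}
For the functionals of \cite{GV15}, conformal and transverse-traceless variations are orthogonal for the Jacobi form. Here the Weyl tensor couples them, and we use $\mathcal N(z)$ to absorb the coupling.

\begin{proposition}\label{Coercive}
If $z$ is transverse-traceless and $f$ is a function, then
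\begin{align*}
Q(z+fg)\ge\tfrac14\|\Delta_Ez\|^2+\|(n-1)\Delta f-nf\|^2.
\end{align*}
\end{proposition}

\begin{proof}
For the variation $fg$ we have $\rho=-(n-1)\Delta f+nf$, so
\begin{align}\label{rhoest}
\|\rho\|^2\ge2n(n-1)\|df\|^2+n^2\|f\|^2,\qquad(\rho,f)\le\tfrac1n\|\rho\|^2\le\|r\|^2.
\end{align}
By \eqref{Btrace}, $B(fg,fg)=-(n-4)\big(2\|df\|^2+|Rm|^2\|f\|^2\big)-4(\rho,f)$. Consequently,
\begin{align*}
Q(fg)\ge3\|\rho\|^2-(n-4)\big(2\|df\|^2+|Rm|^2\|f\|^2\big).
\end{align*}

The tensor $r(fg)$ is the sum of a Hessian and a pure trace term, so it is $L^2$-orthogonal to $r(z)$. The only cross term in \eqref{Qdef} is therefore $2B(z,fg)$. Apply the Cauchy--Schwarz inequality for the nonnegative form $-Rm$ to \eqref{Btrace}. Since $-R_{ijkj}\n_if\n_kf=|df|^2$, this gives
\begin{align*}
2|B(z,fg)|\le2|n-4|\,\|df\|\,\mathcal N(z)^{1/2}\le\mathcal N(z)+(n-4)^2\|df\|^2.
\end{align*}
Combining these estimates with Proposition \ref{TT},
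\begin{align*}
Q(z+fg)\ge\tfrac14\|\Delta_Ez\|^2+3\|\rho\|^2-(n-4)\big((n-2)\|df\|^2+|Rm|^2\|f\|^2\big).
\end{align*}
By \eqref{rhoest} and $|Rm|^2\le2n$, the subtracted term is at most $2\|\rho\|^2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Stable}]
Koiso \cite{Koi78} proved that $\Delta_E$ is injective on transverse-traceless tensors for a closed locally symmetric Einstein manifold of noncompact type with no two-dimensional local factor. Proposition \ref{Coercive} and elliptic estimates therefore give $Q(z+fg)\ge C^{-1}\|z+fg\|^2_{H^2}$.

Let $\theta=\phi^*\tilde g-g$ be as in Lemma \ref{Slice}, and write $\theta=z+fg+\ml_Vg$ with $z$ transverse-traceless. The second variation at a critical metric is gauge invariant, so $Q(\theta)=Q(z+fg)$. Moreover, $\theta$ is the $L^2$-projection of $z+fg$ onto $\ker\delta$, and this projection is bounded on $H^2$. Hence $Q(\theta)\ge C^{-1}\|\theta\|^2_{H^2}$, and \eqref{quant} follows from \eqref{Taylor} with $j=2$. The last assertion holds because, by \eqref{heat}, $\me$ is a linear combination of $a_0,a_1,a_2$.
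\end{proof}

\section{Lengths of closed geodesics}\label{WaveSec}

We return to the general case. Since $g$ has nonpositive curvature, each closed geodesic is non-contractible and minimizes length in its free homotopy class. Only finitely many classes contain a loop of length below a given bound, so the lengths of closed geodesics form a discrete set.

The wave trace $w(t)=\operatorname{Tr}\cos(t\sqrt{-\Delta})$ of any closed manifold is smooth for $t>0$ away from the lengths of closed geodesics \cite{Cha74,DG75}. A metric near $g$ may have degenerate closed geodesics of various indices, and their contributions to $w$ could cancel. We show that this cannot happen for the shortest ones.

\begin{proposition}\label{Length}
Let $g_i\to g$ in $C^\infty$, with each $g_i$ isospectral to $g$. Let $\gamma$ be a closed geodesic of $g$ of length $L$. Then for $i$ large, every loop freely homotopic to $\gamma$ has $g_i$-length at least $L$.
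\end{proposition}

\begin{proof}
Let $\Gamma_L\subset\pi_1(M)$ be the union of the finitely many conjugacy classes represented by closed $g$-geodesics of length $L$. Choose a bounded open interval $J\ni L$ whose closure contains neither $0$ nor any other length of a closed $g$-geodesic. For $i$ large we have:
\begin{enumerate}
\item[(a)] the least $g_i$-length $\ell$ of a loop with class in $\Gamma_L$ lies in $J$;
\item[(b)] every closed $g_i$-geodesic with length in $J$ has its class in $\Gamma_L$.
\end{enumerate}
Statement (a) follows from $C^0$-convergence. Statement (b) holds because a sequence of such geodesics subconverges to a closed $g$-geodesic, which must have length $L$. We fix such an $i$, work with the metric $g_i$, and suppose that $\ell<L$.

Let $U(t,x,y)$ be the kernel of $\cos(t\sqrt{-\Delta})$ on the universal cover. Write $w=w_L+w'$, where
\begin{align*}
w_L(t)=\int_M\sum_{\sigma\in\Gamma_L}U(t,x,\sigma x)\,dV(x)
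\end{align*}
and $w'$ is the corresponding sum over the other deck transformations. The wave front set of $U$ lies in the graph of the geodesic flow. Restricting to the diagonal and integrating, as in \cite[Section 1]{DG75}, we see that $w'$ can be singular at $t>0$ only if $t$ is the length of a closed geodesic whose class is not in $\Gamma_L$. By (b), $w'$ is smooth on $J$. Since $w$ is also the wave trace of $g$, it is smooth on $J\setminus\{L\}$. Hence $w_L$ is smooth near $\ell$. By finite propagation speed, $w_L$ vanishes on $(-\ell,\ell)$. Therefore it vanishes to infinite order at $\pm\ell$.

If $\chi$ is a test function supported in $[-m,m]$, then
\begin{align}\label{growth}
|\langle w_L,\chi\rangle|\le Ce^{Cm}\|\chi\|_{C^k},
\end{align}
with $C$ and $k$ independent of $m$. Indeed, the spectral theorem and local elliptic estimates bound $\int\chi(t)U(t,x,y)\,dt$ by $C(1+m)\|\chi\|_{C^k}$, and for each $x$ at most $Ce^{Cm}$ deck transformations contribute.

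Now let $p_s$ be the heat kernel of the universal cover, and consider
\begin{align*}
\Theta(s)=\int_M\sum_{\sigma\in\Gamma_L}p_s(x,\sigma x)\,dV(x)=\frac1{\sqrt{4\pi s}}\int_\RR e^{-t^2/4s}w_L(t)\,dt.
\end{align*}
Use the infinite order vanishing near $\pm\ell$, and \eqref{growth} with a partition of unity elsewhere. This gives
\begin{align}\label{flat}
\Theta(s)=O\big(s^Ne^{-\ell^2/4s}\big)\quad\text{as }s\to0,\text{ for every }N.
\end{align}

On the other hand, every term in $\Theta$ is positive. The comparison theorem of Cheeger and Yau \cite{CY81} gives $p_s(x,y)\ge C^{-1}s^{-n/2}e^{-d(x,y)^2/4s}$ for $s\le1$ and bounded $d(x,y)$. Choose $x_0$ and $\sigma\in\Gamma_L$ with $d(x_0,\sigma x_0)=\ell$. On the ball of radius $s$ about $x_0$ we have $d(x,\sigma x)\le\ell+2s$. Thus $\Theta(s)\ge C^{-1}s^{n/2}e^{-\ell^2/4s}$ for small $s$, which contradicts \eqref{flat}.
\end{proof}

\section{Infinitesimal rigidity}\label{RigidSec}

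In this section we prove Theorem \ref{Xray}. Subtracting a Lie derivative does not affect \eqref{signs}. So we assume that $\delta h=0$, and show that $h=0$.

\subsection{Decay of correlations}
Write $\tilde M=G/K$, where $G$ is the identity component of the isometry group, and let $o$ be the base point. We may pass to a finite cover of $M$. By \cite[Chapter V]{Rag72} we can then assume that
\begin{align*}
M=\Gamma\backslash G/K,\qquad G=G_1\times\dots\times G_q,\qquad\Gamma=\Gamma_1\times\dots\times\Gamma_q,
\end{align*}
where $\Gamma_i$ is an irreducible cocompact lattice in $G_i$. Let $Y=\Gamma\backslash G$, with its invariant probability measure.

Fix a maximal abelian subspace $\fa\subset\fp$, with root spaces $\fg_\alpha$ and centralizer $\fm$ in $\fk$. A vector $\xi\in\fa$ is \emph{regular} if no root vanishes on it. For a given $\xi$ we write
\begin{align*}
e_t=\exp(t\xi),\qquad\varphi^t(x)=\varphi(xe_t),\qquad f_\xi(x)=h(x_*\xi,x_*\xi),
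\end{align*}
where $x\in Y$ and $\varphi$ is a function on $Y$. Thus $f_\xi^t(x)=h(\dot\gamma,\dot\gamma)$ along the geodesic $\gamma(t)=xe_to$.

Let $\Omega$ be the set of unit vectors in an open Weyl chamber. By the formula for polar coordinates in $\fp$, the map $(x,\xi)\mapsto x_*\xi$ carries the measure
\begin{align}\label{Liouville}
\prod_{\alpha>0}\alpha(\xi)^{\dim\fg_\alpha}\,dx\,d\xi\quad\text{on }Y\times\Omega
\end{align}
to a multiple of the Liouville measure on the unit tangent bundle $SM$.

We use the strong spectral gap for irreducible lattices; see \cite[Section 3]{KM99} and \cite[Section 1]{KSa09}. It gives constants $C,c,k>0$ such that
\begin{align*}
|(\varphi^t,\psi)|\le Ce^{-c|t||\xi|}\|\varphi\|_{H^k}\|\psi\|_{H^k}
\end{align*}
for all $\xi\in\fa\cap\fg_i$ and all smooth functions $\varphi,\psi$ of mean zero on $\Gamma_i\backslash G_i$. Decompose
\begin{align*}
L^2(Y)=\bigoplus_{I\subset\{1,\dots,q\}}L^2_I,\qquad L^2_I=\bigotimes_{i\in I}L^2_0(\Gamma_i\backslash G_i),
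\end{align*}
where $L^2_0$ denotes the functions of mean zero. Operator norms multiply under tensor products of Hilbert spaces. So, after changing the constants,
\begin{align}\label{mix}
|(\varphi^t,\psi)|\le Ce^{-c|t||\xi_I|}\|\varphi\|_{C^k}\|\psi\|_{C^k}\quad\text{for smooth }\varphi,\psi\in L^2_I,
\end{align}
where $\xi_I$ is the component of $\xi$ in $\bigoplus_{i\in I}\fg_i$.

In particular, the flow $e_t$ on $Y$ is exponentially mixing when $\xi$ is regular. On smooth functions of mean zero we can then define
\begin{align}\label{Var}
\Sigma_\xi(\varphi,\psi)=\int_\RR(\varphi^t,\psi)\,dt=\lim_{T\to\infty}\frac1T\Big(\int_0^T\varphi^t\,dt,\int_0^T\psi^t\,dt\Big).
\end{align}
This is a nonnegative symmetric bilinear form.

\subsection{Vanishing of the variance}
Fix a regular $\xi$, and set $f=f_\xi$ and $F_T=\int_0^Tf^t\,dt$. In this subsection constants may depend on $\xi$. Let $\fn^\pm$ be the sum of the $\fg_\alpha$ with $\pm\alpha(\xi)>0$.

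\begin{lemma}\label{Closing}
For all large integers $T$ we have $F_T\ge-C\log T$ on $Y$.
\end{lemma}

\begin{proof}
Fix $x\in Y$ and put $\epsilon=T^{-2}$. Apply exponential mixing to nonnegative bump functions supported in the $\epsilon$-balls about $xe_T$ and $x$. We obtain a positive integer $s\le C\log T$ and elements $u,u'\in G$ within $C\epsilon$ of the identity such that $xe_Tue_su'=x$.

Let $m=T+s$. Set $u_T=u$, $u_m=u'$, and $u_j=1$ for all other $1\le j\le m$. Let $\pi$ be the projection onto $\fn^+\oplus\fn^-$ along $\fm\oplus\fa$. We look for $v_j=\exp V_j$, with $V_j\in\fn^+\oplus\fn^-$ and $V_0=V_m$, which solve
\begin{align*}
\pi\log\big(e_{-1}v_{j-1}^{-1}e_1u_jv_j\big)=0,\qquad1\le j\le m.
\end{align*}
At $u_j=1$, $V_j=0$, the linearization in $V$ is $(V_j)\mapsto(V_j-\operatorname{Ad}(e_{-1})V_{j-1})$. On $\fg_\alpha$-valued sequences this is the identity minus $e^{-\alpha(\xi)}$ times the cyclic shift. Since $\alpha(\xi)\ne0$, its inverse is bounded in the supremum norm independently of $m$. Each equation involves only two of the unknowns, so the nonlinear terms are also bounded independently of $m$. The implicit function theorem therefore gives a solution with $|V_j|\le C\epsilon$. That is,
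\begin{align*}
v_{j-1}^{-1}e_1u_jv_j=e_1z_j,\qquad z_j=\exp(\mu_j+\eta_j),
\end{align*}
with $\mu_j\in\fm$ and $\eta_j\in\fa$ of size $O(\epsilon)$. Multiplying these relations gives
\begin{align}\label{shadow}
xe_jv_j=xv_0e_jz_1\cdots z_j\quad(j<T),\qquad xv_0=xv_0e_mz_1\cdots z_m.
\end{align}

Let $\xi'=\xi+\frac1m\sum\eta_j$. The group $\exp\fm$ fixes $o$ and centralizes $\fa$. So the second identity in \eqref{shadow} says that $t\mapsto xv_0\exp(t\xi')o$ is a closed geodesic with period $m$. By the first, $xv_0\exp(t\xi')$ is within $Cm\epsilon$ of $xe_t$ for $0\le t\le T$. Hence \eqref{signs} gives
\begin{align*}
0\le\int_0^mf_{\xi'}\big(xv_0\exp(t\xi')\big)\,dt\le F_T(x)+Cm^2\epsilon+Cs,
\end{align*}
and the lemma follows.
\end{proof}

\begin{proposition}\label{VarZero}
For every regular $\xi$ we have $\int_Yf_\xi=0$ and $\Sigma_\xi(f_\xi,f_\xi)=0$.
\end{proposition}

\begin{proof}
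Integrating Lemma \ref{Closing} over $Y$ and letting $T\to\infty$ gives $\int_Yf_\xi\ge0$. The integral of $f_\xi$ against \eqref{Liouville} is a positive multiple of $\int\tr h\,dV\le0$. By continuity in $\xi$, we get $\int_Yf_\xi=0$ on each chamber.

Next, we claim that for some $c'>0$,
\begin{align}\label{triple}
\Big|\int_Yf^{-a}ff^{b}\Big|\le Ce^{-c'\max(a,b)}\quad\text{for }a,b\ge0.
\end{align}
By time reversal, it suffices to prove the bound $Ce^{-c'b}$. Put $\varphi=f^{-a}f$. The derivatives of $\varphi$ along $\fm\oplus\fa\oplus\fn^-$ are bounded independently of $a$. The derivatives of $f^b$ along $\fn^+$ are bounded independently of $b$. Let $\varphi_\epsilon(x)$ be the average of $\varphi(x\nu p)$ over $\nu\in\exp\fn^+$ and $p\in\exp(\fm\oplus\fa\oplus\fn^-)$, with respect to smooth probability densities at scale $\epsilon$ about the identity. The derivative bounds and the invariance of the measure on $Y$ give
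\begin{align*}
(\varphi_\epsilon,f^b)=(\varphi,f^b)+O(\epsilon),\qquad\|\varphi_\epsilon\|_{C^k}\le C\epsilon^{-k}.
\end{align*}
By exponential mixing, $|(\varphi,f^b)|\le C\epsilon+C\epsilon^{-k}e^{-cb}$. Optimizing in $\epsilon$ proves \eqref{triple}.

It follows from \eqref{triple} that $\int_YF_T^3=O(T)$. Since $\int_YF_T=0$ and $F_T\ge-C\log T$, we obtain $\int_Y|F_T|=O(\log T)$ and $\int_Y|F_T|^3=O(T)$. By the Cauchy--Schwarz inequality, $\int_YF_T^2=O(\sqrt{T\log T})$. Now \eqref{Var} gives $\Sigma_\xi(f,f)=0$.
\end{proof}

\subsection{The transport equation}
We first treat tensors whose correlations decay uniformly in all directions.

\begin{proposition}\label{Transport}
Let $b$ be a smooth symmetric $2$-tensor on $M$, and put $b_\xi(x)=b(x_*\xi,x_*\xi)$. Assume that $b_\xi\in L^2_{\{1,\dots,q\}}$ and $\Sigma_\xi(b_\xi,b_\xi)=0$ for all $\xi\in\Omega$. Then $b$ is a Lie derivative of $g$.
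\end{proposition}

\begin{proof}
By \eqref{mix}, the constants in this proof are independent of $\xi\in\Omega$. Suppose $\varphi\in L^2_{\{1,\dots,q\}}$ is smooth and $\Sigma_\xi(\varphi,\varphi)=0$. Then
\begin{align}\label{bounded}
\Big\|\int_0^T\varphi^t\,dt\Big\|^2=-\int_\RR\min(|t|,T)\,(\varphi^t,\varphi)\,dt\le C\|\varphi\|^2_{C^k}.
\end{align}
Also $\Sigma_\xi(\varphi,\cdot)=0$, by the Cauchy--Schwarz inequality. Hence the two integrals
\begin{align}\label{udef}
u_\xi=-\int_0^\infty b_\xi^t\,dt=\int_{-\infty}^0b_\xi^t\,dt
\end{align}
converge weakly in $L^2(Y)$ and are equal. Regarding elements of $\fg$ as vector fields on $Y$, we have $\xi u_\xi=b_\xi$ and $\|u_\xi\|\le C$.

We now estimate the derivatives of $u_\xi$. If $W\in\fm\oplus\fa$, then $W$ commutes with the flow, so
\begin{align*}
\Sigma_\xi(Wb_\xi,Wb_\xi)=-\Sigma_\xi(b_\xi,W^2b_\xi)=0.
\end{align*}
By \eqref{bounded}, $\|Wu_\xi\|\le C$. If $W\in\fg_\alpha$ with $\alpha(\xi)>0$, then the first formula in \eqref{udef} and \eqref{mix} give
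\begin{align*}
\|Wu_\xi\|^2=\Big\|\int_0^\infty e^{-t\alpha(\xi)}(Wb_\xi)^t\,dt\Big\|^2\le\frac C{\alpha(\xi)}.
\end{align*}
For $\alpha(\xi)<0$ we use the second formula instead. Altogether,
\begin{align}\label{H1}
\|u_\xi\|^2_{H^1(Y)}\le C\sum_{\alpha>0}\alpha(\xi)^{-1}.
\end{align}
The right-hand side is integrable with respect to \eqref{Liouville}.

Each $u_\xi$ is invariant under the centralizer of $\fa$ in $K$. So $u(x_*\xi)=u_\xi(x)$ defines a function $u\in L^2(SM)$. It satisfies $Xu=b$, where $X$ is the geodesic vector field and $b$ is viewed as a function on $SM$. The horizontal derivatives of $u$ are the derivatives of $u_\xi$ along $\fp$, with $\xi$ fixed. By \eqref{H1} and Fubini's theorem, they lie in $L^2(SM)$.

Expand $u=\sum u_l$ in spherical harmonics on the fibers of $SM$. Parallel transport preserves the degree, so $\sum_l\|\n u_l\|^2<\infty$, where $\n$ is the horizontal gradient. Write $X=X_++X_-$, where $X_\pm$ changes the degree by $\pm1$. Then $\|X_-u_l\|\to0$ as $l\to\infty$. On a closed manifold of nonpositive sectional curvature, the Pestov identity gives
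\begin{align}\label{Beurling}
\|X_-v\|\le(1+l^{-2})\|X_+v\|\quad\text{for $v$ of degree }l\ge2;
\end{align}
see \cite[Section 5]{PSU15}, where sharper constants are obtained. By density, \eqref{Beurling} applies to $u_l$.

The function $b$ has components only in degrees $0$ and $2$, so $X_+u_l=-X_-u_{l+2}$ for $l\ge2$. Iterating \eqref{Beurling}, we get $\|X_-u_3\|\le C\|X_-u_{3+2j}\|$ for all $j$, and hence $X_-u_3=0$. The components of $Xu=b$ in degrees $0$ and $2$ now read $b=Xu_1$. This means that $b=\frac12\ml_Vg$, where $V$ is the vector field dual to $u_1$. By elliptic regularity, $V$ is smooth.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Xray}]
View $h$ as a $K$-equivariant function $Y\to S^2\fp^*$, and let $h_I$ be its component in $L^2_I$. The projections onto the $L^2_I$ commute with $G$, so each $h_I$ is a smooth divergence-free tensor. By Proposition \ref{VarZero}, the constant component $h_\varnothing$ vanishes on $\fa$. Since it is $K$-invariant, $h_\varnothing=0$.

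Let $I\ne\varnothing$, and let $(M_I,g_I)$ be the product of the factors of $M$ indexed by $I$. The tensor $h_I$ is invariant under $G_i$ for $i\notin I$. It therefore has the form
\begin{align*}
h_I=b+\sum_\nu\varphi_\nu\,g_\nu.
\end{align*}
Here $b$ is a tensor on $M_I$, the $\varphi_\nu$ are functions on $M_I$, and the $g_\nu$ are the metrics of the remaining irreducible factors of $\tilde M$. Each $\varphi_\nu g_\nu$ is divergence-free, so $\delta b=0$.

The spaces $L^2_I$ are mutually orthogonal for $\Sigma_\xi$. By Proposition \ref{VarZero}, the function $b_{\xi_I}+\sum_\nu|\xi_\nu|^2\varphi_\nu$ thus lies in the null space of $\Sigma_\xi$ for every regular $\xi$. On $L^2_I$ this form depends only on $\xi_I$, while the numbers $|\xi_\nu|>0$ are arbitrary. Hence $b_{\xi_I}$ and each $\varphi_\nu$ lie in the null space separately.

Proposition \ref{Transport}, applied on $M_I$, now shows that $b$ and each $\varphi_\nu g_I$ are Lie derivatives of $g_I$. Since $\delta b=0$, we get $b=0$. Since $M_I$ has no non-zero conformal Killing fields, we get $\varphi_\nu=0$. Therefore $h=0$.
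\end{proof}

\section{Rigidity for isospectral metrics}

\begin{proof}[Proof of Theorem \ref{Main}]
Suppose $g_i\to g$ in $C^\infty$, where each $g_i$ is isospectral but not isometric to $g$. By Lemma \ref{Slice}, for $i$ large we have $\phi_i^*g_i=g+\theta_i$, with $\delta\theta_i=0$ and $\theta_i\ne0$. Moreover, $\theta_i\to0$ in every $C^k$.

By Proposition \ref{Compact}, for each $j$ the sequence $\theta_i/\|\theta_i\|$ is eventually bounded in $H^j$. A subsequence therefore converges in every $C^k$ to a smooth tensor $h$ with
\begin{align}\label{hlimit}
\|h\|=1,\qquad\delta h=0.
\end{align}
Since $Vol(g+\theta_i)=Vol(g)$, we have $\int\tr\theta_i\,dV=O(\|\theta_i\|^2)$. Hence $\int\tr h\,dV=0$.

Let $\gamma$ be a unit speed closed geodesic of $g$, of length $L$. The loop $\phi_i\circ\gamma$ is freely homotopic to $\gamma$. So for $i$ large, Proposition \ref{Length} gives
\begin{align*}
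L\le\int_0^L\sqrt{1+\theta_i(\dot\gamma,\dot\gamma)}\,dt\le L+\frac12\int_\gamma\theta_i(\dot\gamma,\dot\gamma)\,dt.
\end{align*}
Thus $h$ satisfies \eqref{signs}, and by Theorem \ref{Xray} it is a Lie derivative of $g$. Lie derivatives are orthogonal to $\ker\delta$, so this contradicts \eqref{hlimit}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{Deform}]
Consider the set of $t$ for which $g_t$ is isometric to $g_0$. It is open, by Theorem \ref{Main} applied to $g_t$. It is also closed. Indeed, if $t_i\to t$, then isometries $(M,g_{t_i})\to(M,g_0)$ subconverge to a distance-preserving bijection $(M,g_t)\to(M,g_0)$, which is smooth by the Myers--Steenrod theorem. Hence the set is all of $[0,1]$.
\end{proof}

\end{document}
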